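\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[left=2.3cm,right=2.3cm]{geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capa}{cap}
\setlist[enumerate,1]{label={(\arabic*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{A Bogomolov theorem for arbitrary nef heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

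\begin{abstract}
We determine which subvarieties of a product of curves over $\ov\Q$ can have a Zariski dense set of small points when
each factor carries an arbitrary nef adelic height. Up to coordinatewise correspondence, they are the subgroups of
products of multiplicative groups and elliptic curves. For every other subvariety the essential minimum is bounded
from below by a negative power of the degree, with constants that do not depend on the heights. For factors of higher
dimension we obtain a similar characterisation of the group laws of semiabelian varieties. The proofs rest on a
general position theorem for small points over quasiprojective varieties.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Small points on products of curves}
Let $k=\ov\Q$ and let $X\subset\PP^N$ be a projective variety over $k$. A \emph{nef height} on $X$ is the height
function of a nef adelic metric on $\OO_X(1)$. Any semipositive adelic metric in the sense of \cite{Zh95b} whose height
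is nonnegative gives one. Examples are the Weil height, N\'eron--Tate heights, canonical heights of polarised
endomorphisms, and the heights attached to compact subsets of $\C$. We give a product its Segre embedding and the sum of
the heights of its factors. The \emph{essential minimum} $e(V)$ of a subvariety $V$ is the infimum of the numbers
$\epsilon$ such that the points of height at most $\epsilon$ are Zariski dense in $V$.

The arithmetic Hodge index theorem and the Calabi theorem of Yuan and Zhang \cite{YZ17}, and their local version over
quasiprojective varieties due to Abboud \cite{Ab}, serve to compare two heights that have many small points in common.
These results need no group or dynamical system behind the metrics. Theorems of Bogomolov type go further and decide when
$e(V)=0$, but they concern particular heights: those of tori \cite{Zh95a}, of abelian varieties \cite{Ul,Zh98} and of
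split endomorphisms of $(\PP^1)^s$ \cite{GNY,MSW}. Uniform versions are known for abelian varieties of fixed
dimension \cite{Ku,GGK,LLY} and for split maps of fixed degree \cite{MS,JY}. We prove such a theorem for all nef
heights at once.

Let $V$ be a subvariety of a product of curves $X_1\times\dots\times X_s$ and let $(x_1,\dots,x_s)\in V(\C)$ be generic
over $k$. We say that $V$ is \emph{special} if there are groups $G_i$, each equal to $\Gm$ or to an elliptic curve over $k$,
and a generic point $(g_1,\dots,g_s)$ of a connected algebraic subgroup of $G_1\times\dots\times G_s$, such that $k(x_i)$ and
$k(g_i)$ have the same algebraic closure for every $i$. We write $G_i$ additively and denote by $\hat h$ its Weil or
N\'eron--Tate height. A \emph{circuit} is a minimal algebraically dependent set of coordinates.

\begin{bigthm}\label{bigthm:curves}
Let $X_1,\dots,X_s$ be projective curves with nef heights $h_1,\dots,h_s$ and let $V$ be a subvariety of their product.
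There is an effective constant $C$, depending only on $\dim V$, with the following property. Put $\Delta=C(\deg V)^C$ and
suppose that $e(V)<\epsilon\leq 1/\Delta$.
\begin{enumerate}
\item The variety $V$ is special.
\item One can choose the $g_i$ so that, whenever $x_i$ lies in a circuit with at least three elements, there are
$\lambda>0$ and $a\in G_i(k)$ with
\begin{equation}\label{eq:comparable}
\lambda\hat h(q-a)\leq 4h_i(p)+\Delta\epsilon,\qquad h_i(p)\leq 2\lambda\hat h(q-a)+\Delta\epsilon
\end{equation}
for all but finitely many $k$-points $(p,q)$ of the curve with generic point $(x_i,g_i)$.
\end{enumerate}
\end{bigthm}

So a relation between three or more small points is a group law, and it forces the heights involved to be comparable
to the canonical height of the group. The list is optimal up to finite covers. Indeed, if $V$ is special, pass to covers of the
$X_i$ on which the $g_i$ are morphisms and pull back the canonical heights. Torsion points then show that a component of
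the preimage of $V$ has essential minimum zero.

\begin{bigcor}\label{bigcor:applications}
Let $V\subset(\PP^1)^s$ be a subvariety which is not special and let $\Delta$ be as above.
\begin{enumerate}
\item For all rational maps $f_1,\dots,f_s\in k(z)$ of arbitrary degrees $\geq2$, the essential minimum of $V$ for
$\hat h_{f_1}+\dots+\hat h_{f_s}$ is at least $1/\Delta$.
\item Let $E_1,\dots,E_s\subset\C$ be compact sets stable under complex conjugation. Suppose that $V$ has a Zariski dense
set of points whose $i$-th coordinate is, for every $i$, an algebraic integer with all its conjugates in $E_i$. Then
$\sum_i\log^+\capa(E_i)\geq1/\Delta$, where $\capa$ is the logarithmic capacity.
\end{enumerate}
\end{bigcor}

The new feature of (1) is that the bound is independent of the degrees of the maps. This fails for the special surface
$xyz=1$, whose essential minimum for $f_i=z^d+1$ is at most $3\log2/(d-1)$.

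Theorem \ref{bigthm:curves} is the analogue for heights of the theorem of Elekes and Szab\'o \cite{ES} on varieties that
meet finite grids in many points, in the form given by Bays and Breuillard \cite{BaBr}. One difference is that the additive
group, which is on their list, does not occur here. Let us also say what the theorem does not do. Every curve is special, so it gives no
information when $\dim V=1$. It bounds the essential minimum but not the degree of the closure of the small points.
Finally it needs an archimedean place, since over a function field every constant variety has dense points of Weil height zero.

\subsection{Relations in higher dimension}
Let $s\geq3$ and let $X_1,\dots,X_s$ have the same dimension $n\geq1$. A subvariety $V$ of their product is an
\emph{$s$-gon} if its projection to any $s-1$ factors is dominant and generically finite. It \emph{comes from} a connected
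commutative algebraic group $G$ if, for a generic point $(x_i)$ of $V$, there are generic points $g_i$ of $G$ such that
$g_1+\dots+g_s=0$ and such that $k(x_i)$ and $k(g_i)$ have the same algebraic closure.

\begin{bigthm}\label{bigthm:semiabelian}
For all $n,s,D$ there is $c>0$ with the following property. If $X_1,\dots,X_s$ are projective varieties of dimension $n$
with nef heights and $V$ is an $s$-gon of degree at most $D$ with $e(V)<c$, then $V$ comes from a semiabelian variety.
\end{bigthm}

Our proof does not make $c$ effective when $n\geq2$. It does give $c=1/(CD^C)$, with $C=C(n,s)$ effective, if one only asks
for a commutative group.

\subsection{General position of small points over quasiprojective varieties}
We regard a subvariety $V\subset B\times X$ as a family, whose \emph{members} are the irreducible components of the general
fibres of $V\to B$. It is a \emph{web} if only finitely many members pass through a general point of the image of $V$ in
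$X$. The groups in the previous theorems are produced from the next result.

\begin{bigthm}\label{bigthm:web}
Let $B,X$ be projective varieties with nef heights. If $V\subset B\times X$ is not a web, then
$e(V)\geq 1/(C(\deg V)^C)$, where $C$ is effective and depends only on $\dim V$.
\end{bigthm}

For the family of translates of a subvariety of an abelian variety which is not a coset, this recovers the positivity of the essential minimum
proved in \cite{Ul,Zh98}. For tori much better exponents are known \cite{AD}. Webs also appear in Zhong's work \cite{Zho} on plane polynomial maps with many periodic
curves.

Theorem \ref{bigthm:web} follows in turn from a statement on finite sets of points, which holds for the adelic line
bundles of \cite{YZ}. If $\ov L$ is nef over a quasiprojective variety $U$ of dimension $d$ and $L^d>0$, the \emph{slope}
of a rational map $\xi:U\dashrightarrow\PP^{r-1}$ is $\xi^*\OO(1)\cdot L^{d-1}/L^d$, the pull-back being taken on a model where
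$\xi$ is a morphism.

\begin{bigthm}\label{bigthm:position}
Let $m,r\geq2$ and $\delta,\epsilon>0$. For $1\leq i\leq m$ let $U_i$ be a quasiprojective variety over $k$ of dimension at most $n$,
let $\ov L_i$ be a nef adelic line bundle with $L_i^{\dim U_i}>0$, and let $\xi_i:U_i\dashrightarrow\PP^{r-1}$ be a rational map
of slope at most $\delta$ whose image lies in no hyperplane. There are proper closed subsets $Z_{ij}\subset U_i\times U_j$
with the following property. If $x_i\in U_i(k)$ satisfy $h_{\ov L_i}(x_i)\leq\epsilon$ for all $i$ and $(x_i,x_j)\notin Z_{ij}$
for all $i\neq j$, then the lines $\xi_i(x_i)$ span a subspace of $k^r$ whose dimension $\rho$ satisfies
\begin{equation}\label{eq:position}
\frac1\rho\leq\frac1m+\frac1r+6\sqrt{n\delta\epsilon}.
\end{equation}
\end{bigthm}

The proof follows the variational principle of Szpiro, Ullmo and Zhang \cite{SUZ}, with plurisubharmonic envelopes as in
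Berman and Boucksom \cite{BeBo}. Quantitative equidistribution theorems such as \cite{FRL,Yap} involve the regularity of the
metric. Here the local Hodge index inequality and an integration by parts bound the error by a geometric intersection number.
This leaves us free to adapt the test function to the metric. We use the balanced hermitian forms of Bourguignon, Li and Yau
\cite{BLY}, which Forster \cite{Fo} applied to bound ranks of matrices, and we conclude with the trace inequality behind
the Welch bound \cite{We}.

\section{Adelic line bundles and heights}

\subsection{Terminology}
Varieties are irreducible and defined over $k$ unless we say otherwise. A property holds at a \emph{general} point if it holds on a dense open set.
Generic points are taken in $\C$. For tuples $a,b$ of complex points we write $\acl(a)$ for the algebraic closure of $k(a)$ in $\C$,
$\loc(a/b)$ for the smallest variety defined over $\acl(b)$ that contains $a$, and $\loc(a)$ when $b$ is empty. We say that $a$ and $b$ are
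\emph{independent over $c$} if $\loc(a/b,c)=\loc(a/c)$. This relation is symmetric and implies
$\acl(a,c)\cap\acl(b,c)=\acl(c)$. Given $a,b,c$, some conjugate of $a$ by an automorphism of $\C$ fixing $\acl(c)$ is independent of $b$
over $c$.

In this language, the family $\loc(b,x)$ is a web if and only if its generic member $\loc(x/b)$ is defined over $\acl(x)$.
We take this as the precise definition, and we also say that $(b,x)$ is a web.

Conditions on the dimensions of images and of irreducible components of fibres and fibre products are constructible in
algebraic families. Such a condition, for instance being a web, holds for the geometric generic member of a family if and only if it holds
for a dense set of members, and it then holds for the general member.

\subsection{Nef adelic line bundles}
The reference for this section is \cite{YZ}. Adelic line bundles have rational coefficients and are defined over some number field $K$.
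Heights and arithmetic intersection numbers are divided by $[K:\Q]$. We write $L$ for the geometric part of $\ov L$. Intersection numbers of nef
adelic line bundles are nonnegative. Let $U$ be quasiprojective of dimension $n$. We use the following results.

\begin{thm}[\cite{Zh95b}, \cite{Yu}, Chapters 4 and 5 of \cite{YZ}]\label{thm:facts}\leavevmode
\begin{enumerate}
\item If $\ov L$ is nef and $L^n>0$, then the essential minimum of $h_{\ov L}$ lies between $\ov L^{n+1}/((n+1)L^n)$ and $\ov L^{n+1}/L^n$.
\item If $\ov M,\ov N$ are nef and $\ov M^{n+1}>(n+1)\ov M^n\cdot\ov N$, then $\ov M-\ov N$ is big. In particular
$h_{\ov N}\leq h_{\ov M}$ at a general point.
\item If $\ov L$ is nef and $L^n>0$, then for every $\ov M$ there is $c>0$ such that $h_{\ov M}\leq c(h_{\ov L}+1)$ at a general point.
\item Let $U\to B$ be projective and flat of relative dimension $d$, with integral fibres and smooth base, and let $\ov L$ be nef. The Deligne
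pairing $\ov N=\langle\ov L,\dots,\ov L\rangle$ is nef over $B$, one has $h_{\ov N}(b)=(\ov L_{|U_b})^{d+1}$, and the projection formula holds
for arithmetic and geometric intersection numbers.
\end{enumerate}
\end{thm}

The \emph{slope} of $N$ with respect to $L$ is $N\cdot L^{n-1}/L^n$. If $N_i$ has slope $\delta_i$ with respect to $L_i$ over a variety of dimension $n_i$,
for $i=1,2$, then over the product the slope $\delta$ of $N_1+N_2$ with respect to $L_1+L_2$ is given by
\begin{equation}\label{eq:slope}
(n_1+n_2)\delta=n_1\delta_1+n_2\delta_2 .
\end{equation}

\begin{lemme}\label{lemme:comparison}
Let $n\geq1$ and let $\ov L,\ov N$ be nef with $L^n>0$. Suppose that $N$ has slope at most $\theta\in\Q_{>0}$ and put
$\nu=\ov N\cdot\ov L^n/L^n$. For every $\eta>0$ we have at a general point
\begin{equation}\label{eq:comparison}
\nu/3-n\theta h_{\ov L}-\eta\leq h_{\ov N}\leq2\nu+2n\theta h_{\ov L}+\eta .
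\end{equation}
\end{lemme}
\begin{proof}
Let $\ov M=n\theta\ov L+\ov N$. We have $\ov M^{n+1}\geq(n+1)(n\theta)^n\nu L^n$. The Khovanskii--Teissier inequalities give
$N^j\cdot L^{n-j}\leq\theta^jL^n$, hence $M^n\leq(n\theta)^n(1+1/n)^nL^n\leq3(n\theta)^nL^n$. By Theorem \ref{thm:facts}(1) the essential minimum
of $h_{\ov M}$ is at least $\nu/3$. This is the lower bound.

Now put $t=2n\theta$ and $a=2\nu+\eta$, and let $\ov M$ be $t\ov L$ with its archimedean metrics multiplied by $e^{-a}$, so that
$h_{\ov M}=th_{\ov L}+a$. Then $\ov M^{n+1}\geq(n+1)at^nL^n$, while
\[
\ov M^n\cdot\ov N=t^n\nu L^n+nat^{n-1}N\cdot L^{n-1}\leq(\nu+a/2)t^nL^n<at^nL^n .
\]
The upper bound follows from Theorem \ref{thm:facts}(2).
\end{proof}

\subsection{Fibres and fibre products}\label{subsec:small}
In this subsection all ambient varieties are projective and carry nef heights. Projecting to some of the factors of a product increases neither the degree nor the
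essential minimum of a subvariety.

\begin{lemme}\label{lemme:fibres}
Let $V\subset B\times X$ have dimension $v$ and degree $D$, and let $\epsilon>e(V)$. There is a dense open subset $B^\circ$ of the image of $V$ in $B$
such that, if $b\in B^\circ(k)$ has height at most $\epsilon$, then every irreducible component $Y\subset X$ of $V_b$ satisfies
\[
\deg Y\leq D,\qquad e(Y)\leq4(v+1)D\epsilon .
\]
Such points $b$ are Zariski dense in $B^\circ$.
\end{lemme}
\begin{proof}
We may assume that $V\to B$ is onto. The last assertion follows from $e(B)\leq e(V)$. Let $m=\dim B$ and $d=v-m$. The case $m=0$ is clear, so let $m\geq1$.
Write $\ov L_B,\ov L_X$ for the adelic line bundles of the two factors. A general fibre has degree at most $L_X^d\cdot L_B^m\cdot V\leq D$.

Let $V'$ be the normalisation of $V$ and let $V'\to B'\to B$ be the Stein factorisation. The components of a general fibre $V_b$ are birational images of the fibres of $V'$ over the
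points $b'$ above $b$. Over a dense open subset of $B'$, Theorem \ref{thm:facts}(4) applied to $\ov L_X$ gives a nef $\ov N$. We have $L_B^m\geq1$ over $B'$, and
\[
N\cdot L_B^{m-1}=L_X^{d+1}\cdot L_B^{m-1}\cdot V\leq D,\qquad
\ov N\cdot\ov L_B^m\leq(\ov L_X+\ov L_B)^{v+1}\cdot V\leq(v+1)D\epsilon ,
\]
the last inequality by Theorem \ref{thm:facts}(1). The same theorem gives $e(Y)\leq h_{\ov N}(b')$. By Lemma \ref{lemme:comparison} with $\theta=D$ and $\eta=\epsilon$, this is at most
$2(v+1)D\epsilon+2mD\epsilon+\epsilon$ when $b$ is general and of height at most $\epsilon$.
\end{proof}

\begin{lemme}\label{lemme:product}
Let $V_1=\loc(a,c)$ and $V_2=\loc(c,b)$ have dimension at most $v$, degree at most $D$ and essential minimum less than $\epsilon$.
If $a$ and $b$ are independent over $c$, then $W=\loc(a,c,b)$ satisfies $\deg W\leq4^vD^2$ and $e(W)\leq5(v+1)D\epsilon$.
\end{lemme}
\begin{proof}
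By independence $W$ is a component of the fibre product of $V_1$ and $V_2$ over $\loc(c)$. This fibre product is a linear section of $V_1\times V_2$ in the Segre
embedding, so B\'ezout's inequality gives the first bound. A general fibre of $W\to V_1$ is a union of components of the corresponding fibre of $V_2\to\loc(c)$.
Points of height at most $\epsilon$ are dense in $V_1$, and we apply Lemma \ref{lemme:fibres} to the fibres of $V_2$ over their images.
\end{proof}

The following convention is in force in Sections \ref{sec:families} and \ref{sec:groups}. We fix a subvariety $V$ of a product and a number $\epsilon>e(V)$. The letter $\Delta$ stands for a
quantity $C(\deg V)^C$, where $C$ is effective, depends only on $\dim V$, and may grow from one occurrence to the next. A tuple of complex points of the factors
is \emph{small} if its locus has degree at most $\Delta$ and essential minimum less than $\Delta\epsilon$. A generic point of $V$ is small, and so are subtuples and conjugates
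of small tuples. By Lemma \ref{lemme:product}, if $(a,c)$ and $(c,b)$ are small and $a,b$ are independent over $c$, then $(a,c,b)$ is small. Every tuple that we consider is obtained by
a number of such steps bounded in terms of $\dim V$.

\section{General position of small points}

\subsection{A local estimate}
Let $X$ be a smooth complex projective variety of dimension $d$ and let $\ov L$ be an ample line bundle with a continuous semipositive metric of curvature $\omega$.
For a continuous function $u$, let $\ov\OO(u)$ be the trivial line bundle with $\|1\|=e^{-u}$. We normalise $dd^c$ so that
$\ov L(u)=\ov L+\ov\OO(u)$ has curvature $\omega_u=\omega+dd^cu$. If $\omega_u\geq0$, we have the local intersection numbers
\[
I_j(u)=\ov\OO(u)\cdot\ov L(u)^j\cdot\ov L^{d-j}=\int_Xu\,\omega_u^j\wedge\omega^{d-j},\qquad 0\leq j\leq d.
\]

\begin{prop}\label{prop:local}
Let $\phi:X\to[0,1]$ be smooth with $dd^c\phi\geq-\alpha$, where $\alpha$ is a smooth closed semipositive form. For every $t>0$ there is a continuous
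function $u$ with $0\leq u\leq t\phi$ and $\omega_u\geq0$ such that, for all $j$,
\begin{equation}
I_j(u)\geq t\int_X\phi\,\omega^d-d\,t^2\,[\alpha]\cdot L^{d-1}.
\end{equation}
\end{prop}
\begin{proof}
Let $u$ be the upper envelope of the $\omega$-plurisubharmonic functions bounded above by $t\phi$. Since $L$ is ample and its metric is continuous, $u$ is continuous,
$\omega_u\geq0$, and $\omega_u^d$ is carried by $\{u=t\phi\}$; see \cite{BT,BeBo}. The zero function is a competitor, so $0\leq u\leq t$. The local Hodge index inequality
\cite{YZ17,Ab} reads
\[
I_{j+1}(u)-I_j(u)=\ov\OO(u)^2\cdot\ov L(u)^j\cdot\ov L^{d-1-j}\leq0 .
\]
Hence $I_j(u)\geq I_d(u)=t\int\phi\,\omega_u^d$. Integrating by parts and using $u\,dd^c\phi\geq-t\alpha$, we get
\[
\int_X\phi\,(\omega_u^d-\omega^d)=\sum_{j=0}^{d-1}\int_Xu\,dd^c\phi\wedge\omega_u^j\wedge\omega^{d-1-j}\geq-d\,t\,[\alpha]\cdot L^{d-1}.\qedhere
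\]
\end{proof}

\subsection{The test function}
Given a hermitian inner product on $\C^r$, let $\Pi(x)$ be the orthogonal projection onto the line $x\in\PP^{r-1}(\C)$, and let $\omega_{FS}$ be the Fubini--Study form in the class of $\OO(1)$.
The next lemma is due to \cite{BLY}; see also \cite{Fo}. We recall its proof.

\begin{lemme}\label{lemme:balanced}
If a probability measure $\mu$ on $\PP^{r-1}(\C)$ gives no mass to hyperplanes, there is an inner product such that $\int\Pi\,d\mu=\frac1r\mathrm{Id}$.
\end{lemme}
\begin{proof}
Start from any inner product and consider the continuous function $F(A)=\int\log(\|Av\|/\|v\|)\,d\mu([v])$ on $\mathrm{SL}_r(\C)$. By compactness there is $0<c<1$ such that
$\mu\{|l(v)|<c\|v\|\}\leq1/(2r)$ for all linear forms $l$ of norm one. For each $A$ there is such a form with $\|Av\|\geq\|A\|\,|l(v)|$, and we always have
$\|Av\|\geq\|A\|^{1-r}\|v\|$. Thus $F(A)\geq\frac12\log\|A\|+\log c$, and $F$ has a minimum $A$. For the norm $v\mapsto\|Av\|$, the vanishing of the
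derivative says that $\int\tr(H\Pi)\,d\mu=0$ for every hermitian $H$ of trace zero.
\end{proof}

\begin{lemme}\label{lemme:hessian}
The function $\Phi(x,y)=\tr(\Pi(x)\Pi(y))$ on $\PP^{r-1}\times\PP^{r-1}$ takes values in $[0,1]$ and satisfies
$dd^c\Phi\leq2(p_1^*\omega_{FS}+p_2^*\omega_{FS})$.
\end{lemme}
\begin{proof}
We have $\Phi([v],[w])=|\langle v,w\rangle|^2/(\|v\|^2\|w\|^2)$. This is the restriction to the Segre variety of $Q(z)=\langle Sz,z\rangle/\|z\|^2$, where $S$ is the hermitian involution of
$\C^r\otimes\C^r$ that exchanges the factors. Let $z_0$ be a unit vector with $Q(z_0)\geq0$ and use the chart $z_0+z$ with $z\perp z_0$. The term of type $(1,1)$ in the expansion of
$Q$ at $z=0$ is $\langle Sz,z\rangle-Q(z_0)\|z\|^2\leq\|z\|^2$. For the Fubini--Study potential $\frac12\log(1+\|z\|^2)$ it is $\frac12\|z\|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{bigthm:position}}
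We first show that, at the cost of multiplying $\epsilon$ and $\delta$ by $1.01$, we may assume that $U_i$ is smooth and projective, that $L_i$ is ample and that $\xi_i$ is a morphism.
We drop the index $i$ for this step. By the definition of nefness there is a strongly nef $\ov A$ such that, for every integer $a\geq1$, the bundle $\ov L+a^{-1}\ov A$ is a limit of nef
model line bundles $\ov M_j$. Thus $h_{\ov M_j}\leq h_{\ov L}+a^{-1}h_{\ov A}+\eta_jh_{\ov E}$, where $\ov E$ is a boundary divisor and $\eta_j\to0$. Take a smooth projective birational model of $U$ on which
$\ov M_j$ is defined and $\xi$ is a morphism, and on it a nef $\ov H$ with $H$ ample. By Theorem \ref{thm:facts}(3), each of $h_{\ov A},h_{\ov E},h_{\ov H}$ is bounded above on the
points of a dense open set where $h_{\ov L}\leq\epsilon$. Geometric intersection numbers are continuous under these approximations. So we may replace $\ov L$ by
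$\ov M_j+\eta\ov H$, choosing first $a$ large, then $j$ large, then $\eta$ small. The closed sets that we discard are added to the $Z_{ij}$.

It is now enough to prove \eqref{eq:position} in this situation with $5.8$ in place of $6$. Let $K$ be a totally imaginary number field over which everything is defined.
For $\sigma:K\to\C$, let $\mu_{i,\sigma}$ be the probability measure proportional to $c_1(\ov L_i)_\sigma^{\dim U_i}$. It gives no mass to proper subvarieties. Apply Lemma \ref{lemme:balanced} to
$\frac1m\sum_i\xi_{i*}\mu_{i,\sigma}$, making conjugate choices at conjugate embeddings. We obtain projections $\Pi_\sigma$, and the positive operators
$P_{i,\sigma}=\int\Pi_\sigma\circ\xi_i\,d\mu_{i,\sigma}$ have sum $\frac mr\mathrm{Id}$. In particular
\begin{equation}\label{eq:sum}
\sum_{i\neq j}\tr(P_{i,\sigma}P_{j,\sigma})\leq\tr\Big(\big(\textstyle\sum_iP_{i,\sigma}\big)^2\Big)=\frac{m^2}r .
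\end{equation}
Let $\kappa_{ij}$ be the average of $\tr(P_{i,\sigma}P_{j,\sigma})$ over $\sigma$. For $x\in U_i(k)$ and $y\in U_j(k)$ defined over a finite extension $K'$ of $K$, put
\[
\Phi_{ij}(x,y)=\frac1{[K':\Q]}\sum_{\sigma:K'\to\C}\tr\big(\Pi_{\sigma|K}(\sigma(\xi_i(x)))\,\Pi_{\sigma|K}(\sigma(\xi_j(y)))\big).
\]
This does not depend on $K'$.

Fix $i\neq j$ and consider $\ov L=\ov L_i+\ov L_j$ over $U_i\times U_j$, of dimension $d$. Its normalised measure at $\sigma$ is $\mu_{i,\sigma}\otimes\mu_{j,\sigma}$.
At each $\sigma$ apply Proposition \ref{prop:local} to $\phi_\sigma(x,y)=1-\tr(\Pi_\sigma(\xi_ix)\Pi_\sigma(\xi_jy))$, with the form $\alpha$ given by Lemma \ref{lemme:hessian}. By \eqref{eq:slope} we have
$d\,[\alpha]\cdot L^{d-1}\leq4n\delta L^d$. The resulting functions $u=(u_\sigma)$ are nonnegative, so they define a nef adelic line bundle $\ov L(u)$, and
\[
\frac{\ov L(u)^{d+1}}{(d+1)L^d}=\frac{\ov L^{d+1}+[K:\Q]^{-1}\sum_\sigma\sum_{l=0}^dI_l(u_\sigma)}{(d+1)L^d}\geq t(1-\kappa_{ij})-4n\delta t^2 .
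\]
On the other hand $h_{\ov L(u)}(x,y)\leq2\epsilon+t(1-\Phi_{ij}(x,y))$ when $x$ and $y$ have height at most $\epsilon$. Take $t=\sqrt{\epsilon/(2n\delta)}$, so that
$2\epsilon/t+4n\delta t=\sqrt{32n\delta\epsilon}$, and note that $\sqrt{32}<5.8$. By Theorem \ref{thm:facts}(1) there is a proper closed set $Z_{ij}$ outside which all such pairs satisfy
\begin{equation}\label{eq:pair}
\Phi_{ij}(x,y)\leq\kappa_{ij}+5.8\sqrt{n\delta\epsilon}.
\end{equation}

Let $x_1,\dots,x_m$ be as in the theorem, defined over $K'$. For each embedding $\sigma$ of $K'$, the hermitian operator $\sum_i\Pi_{\sigma|K}(\sigma(\xi_i(x_i)))$ has trace $m$ and rank $\rho$.
By the Cauchy--Schwarz inequality its square has trace at least $m^2/\rho$. Averaging over $\sigma$ and using \eqref{eq:sum} and \eqref{eq:pair}, we find
\[
\frac{m^2}\rho\leq m+\sum_{i\neq j}\Phi_{ij}(x_i,x_j)\leq m+\frac{m^2}r+5.8\,m^2\sqrt{n\delta\epsilon}.
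\]
This proves the theorem. \qed

\section{Families of subvarieties}\label{sec:families}

\subsection{Subvarieties through two general points}
\begin{prop}\label{prop:two-points}
Let $X$ be a projective variety of dimension $n\geq1$ with a nef height and let $D\geq1$ be an integer. There is a proper closed subset $Z\subset X\times X$ which contains $Y\times Y$ for
every subvariety $Y\neq X$ with
\[
\deg Y\leq D,\qquad e(Y)<(20D)^{-2n-1}.
\]
\end{prop}
\begin{proof}
Put $\epsilon=(20D)^{-2n-1}$ and $\delta=2nD$. Let $\xi$ be a finite linear projection $X\to\PP^n$ followed by the Veronese embedding of degree $\delta$. Its slope is $\delta$, and
$r=\binom{\delta+n}n\leq(9D)^n$. The image of $Y$ in $\PP^n$ lies in a hypersurface of degree $D$, and
\[
\binom{\delta-D+n}n=r\prod_{i=1}^n\Big(1-\frac D{\delta+i}\Big)\geq\frac r2 .
\]
So $\xi(Y)$ spans a subspace of dimension at most $r/2$. We have $36n\delta r^2\epsilon\leq72n^2\,81^n/20^{2n+1}<1$, so we can fix $m\geq2$ with $1/m+6\sqrt{n\delta\epsilon}<1/r$.
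Apply Theorem \ref{bigthm:position} to $m$ copies of $(X,\xi)$ and let $Z$ be the union of the $Z_{ij}$. If $Y\times Y\not\subset Z$, then $Y$ contains $m$ points of height at most $\epsilon$
with all pairs outside $Z$, because such points are dense in $Y$. For these points \eqref{eq:position} gives $\rho>r/2$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{bigthm:web}}
Call a family \emph{connecting} if its members are proper subvarieties of the variety $X'$ which they sweep out, and if two independent generic points of the generic member form a generic point of
$X'\times X'$. We shall construct a connecting family of degree at most $\Delta$ and essential minimum less than $\Delta\epsilon$.

Let $(b,x)$ be a small tuple which is not a web, for instance a generic point of $V$. Put $Y=\loc(x/b)$, let $x'$ be generic in $Y$ over $\acl(b,x)$, and put $Y'=\loc(x'/x)$.
Then $(b,x,x')$ is small and $Y\subset Y'$. The inclusion is strict, since $Y$ is not defined over $\acl(x)$. If $(x,x')$ is not a web, we replace $(b,x)$ by $(x,x')$ and start again. The dimension of the
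members increases each time. After at most $\dim V$ steps we may therefore assume that $Y'$ is defined over $\acl(x')$ as well as over $\acl(x)$.

Then $Y'$ is defined over $F=\acl(x)\cap\acl(x')$. Since $x$ and $x'$ are independent over $b$, we have $F\subset\acl(b)$, so that $x$ and $x'$ are conjugate over $F$. As $x'$ is generic in $Y'$ over $\acl(x)$, the pair $(x,x')$ is generic in
$Y'\times Y'$ over $F$. Thus the locus of $(b,x)$ over $F$ is a connecting family.

To specialise it, choose $x_0$ generic in $Y'$ over $\acl(b,x,x')$. The point $x_0$ is conjugate to $x'$ over $\acl(x)$ and independent of $b$ over $x$. Hence $(x_0,b,x)$ is small and
$F\subset\acl(x_0)$. Moreover $x_0$ is independent of $(b,x)$ over $F$, so $\loc(b,x/x_0)$ is the connecting family just found. By constructibility, the general fibre of
$\loc(x_0,b,x)\to\loc(x_0)$ has a component which is a connecting family. By Lemma \ref{lemme:fibres} there is one, say $T$, defined over $k$, with $\deg T\leq\Delta$ and $e(T)<\Delta\epsilon$.

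Let $X'$ be the variety swept out by $T$. Its dimension is at most $\dim V$. Apply Lemma \ref{lemme:fibres} to $T$. Over a dense set of parameters, all members $Y_1$ satisfy $\deg Y_1\leq\Delta$ and $e(Y_1)<\Delta\epsilon$.
Since $T$ is connecting, the union of the corresponding $Y_1\times Y_1$ is dense in $X'\times X'$. Proposition \ref{prop:two-points} yields $\Delta\epsilon\geq(20\Delta)^{-2\dim V-1}$, and we let $\epsilon$ decrease to $e(V)$. \qed

\section{Relations between small points}\label{sec:groups}
We now assume $\epsilon\leq1/\Delta$, with a constant so large that Theorem \ref{bigthm:web} applies to the small tuples constructed below. Each of them is therefore a web, however it is split in two.

\subsection{Construction of the group}
We call $(x_1,\dots,x_s)$ an $s$-gon if it is a generic point of one. For $s\geq4$ it is \emph{abelian} if $((x_3,\dots,x_s),(x_1,x_2))$ is a web for every ordering of the coordinates.
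For $s=3$, let $(x_1',x_2')$ be a conjugate of $(x_1,x_2)$ over $\acl(x_3)$, independent of it over $x_3$. Then $(x_1,x_2,x_1',x_2')$ is a $4$-gon, and we call the $3$-gon abelian if this $4$-gon is abelian.
If the $3$-gon is small, so is the $4$-gon. Hence \emph{small $s$-gons are abelian}.

We use Hrushovski's abelian group configuration theorem, in the form proved by Chernikov, Peterzil and Starchenko.

\begin{thm}[Theorem F of \cite{CPS}]\label{thm:configuration}
Over an algebraically closed field of characteristic zero, an abelian $s$-gon with $s\geq3$ comes from a connected commutative algebraic group.
\end{thm}

Let us explain how this follows from the cited statement. For $s\geq4$ it provides, after an extension of the base field, a connected type-definable abelian group and the points $g_i$. In an algebraically closed field
such a group is algebraic. For $s=3$ we apply it to the $4$-gon and get $g_1+g_2+g_1'+g_2'=0$. The point $x_3$ is algebraic over $(g_1,g_2)$ and over $(g_1',g_2')$, and these pairs are independent over $g_1+g_2$.
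So $x_3$ is algebraic over $g_3=-g_1-g_2$, and conversely by dimension. Finally, the extension of the base field is removed by spreading out the group and the locus of $(x_i,g_i)_i$ and specialising.

\subsection{Arithmetic progressions}
Let $(x_1,\dots,x_s)$ be a small $s$-gon which comes from $G$, with points $g_i$. Write $x=x_1$, $g=g_1$ and $n=\dim G$.

\begin{lemme}\label{lemme:translation}
There are a tuple $b$ independent of $x$ and an automorphism $\tau$ of $\C$ fixing $\acl(b)$, such that $(b,x,\tau x)$ is small and $\tau g=g+t$ for some $t\in G(\acl(b))$ which is generic over $k$.
\end{lemme}
\begin{proof}
Put $y=(x_3,\dots,x_s)$. Let $\sigma$ be an automorphism fixing $\acl(y)$ such that $(\sigma x_1,\sigma x_2)$ is independent of $(x_1,x_2)$ over $y$, and put $b=(x_2,\sigma x_2)$. Then $(b,x,\sigma x)$ is small.
As $\sigma x_2$ is independent of $y$, it is independent of $(x_1,x_2)$. So $x_1,x_2,\sigma x_2$ are independent, and by symmetry so are $\sigma x_1,\sigma x_2,x_2$. The point $t=\sigma g-g=g_2-\sigma g_2$ is generic and algebraic over $b$.
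Both $\acl(x)$ and $\acl(\sigma x)$ are linearly disjoint from $\acl(b)$ over $k$. Hence the restriction of $\sigma$ to $\acl(x)$ extends to an automorphism $\tau$ fixing $\acl(b)$.
\end{proof}

Let $\wt X$ be the normalisation of $\loc(x)$ in $k(x,g)$, with generic point $\wt x$. We view $g$ as a rational map $\wt X\dashrightarrow G$, and we write $\ov L$ and $h$ for the adelic line bundle and the height pulled back to $\wt X$. Put
\[
P=\loc(\wt x,\tau\wt x,\dots,\tau^{11}\wt x)\subset\wt X^{12}.
\]
The tuples $(b,\tau^jx,\tau^{j+1}x)$ are conjugate, and $\tau^{j+1}x$ is algebraic over $(b,\tau^jx)$. So $(b,x,\dots,\tau^{11}x)$ is small. We also have $\tau^jg=g+jt$, and these points are pairwise independent. To sum up:
\begin{equation}\label{eq:progression}
\begin{gathered}
e(P)<\Delta\epsilon,\quad P\text{ dominates the product of any two factors, and}\\
g(p_0),\dots,g(p_{11})\text{ is an arithmetic progression for general }(p_0,\dots,p_{11})\in P.
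\end{gathered}
\end{equation}
The next lemma shows that such progressions cannot lie in the additive group. The one after it describes what they imply in the other groups.

\begin{lemme}\label{lemme:additive}
For $0\leq j\leq11$ let $U_j$ be a projective variety of dimension at most $n$ with a nef adelic line bundle whose geometric part is ample, and let $u_j$ be a nonconstant rational function on $U_j$ of slope at most $\delta$.
Suppose that $T\subset\prod_jU_j$ dominates the product of any two factors and that $u_0,\dots,u_{11}$ is an arithmetic progression on $T$. Then $e(T)\geq1/(144^2n\delta)$.
\end{lemme}
\begin{proof}
Consider the dominant maps $\xi_j:U_j\times U_j\dashrightarrow\PP^2$ given by $\xi_j(p,p')=(1:u_j(p):u_j(p'))$. By \eqref{eq:slope} they have slope at most $\delta$. At a general point of $T\times T$ their twelve values form a progression
in the affine plane, so they are collinear. Let $\epsilon'>e(T)$. The variety $T\times T$ dominates each $U_i^2\times U_j^2$, so we can apply Theorem \ref{bigthm:position} to a general pair of points of $T$ of height at most $\epsilon'$. With $m=12$, $r=3$ and $\rho\leq2$ we get
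\[
\frac12\leq\frac1{12}+\frac13+6\sqrt{2n\cdot\delta\cdot2\epsilon'}.\qedhere
\]
\end{proof}

\begin{lemme}\label{lemme:canonical}
Let $\pi:G\to A$ be a homomorphism, where $A$ is an abelian variety with a symmetric ample line bundle $H$, or $A=\Gm\subset\PP^1$ with $H=\OO(1)$. Let $\hat h$ be the canonical height. Suppose that the pull-back of $H$ by
$(p,q)\mapsto\pi g(p)-\pi g(q)$ has slope at most $\theta\in\Q_{>0}$ over $\wt X^2$. Then there is $a\in A(k)$ such that, for general $p\in\wt X(k)$,
\begin{equation}
\hat h(\pi g(p)-a)\leq4n\theta h(p)+\theta\Delta\epsilon .
\end{equation}
\end{lemme}
\begin{proof}
Let $\ov N$ be this pull-back with its canonical metric, and apply Lemma \ref{lemme:comparison} over $\wt X^2$, which has dimension $2n$. Let $\epsilon'=\Delta\epsilon>e(P)$. At a general point of $P$ we have
$h_{\ov N}(p_9,p_0)\geq9h_{\ov N}(p_1,p_0)$ by \eqref{eq:progression}, and \eqref{eq:comparison} holds for both pairs. Choosing this point of height at most $\epsilon'$, we obtain
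\[
9(\nu/3-2n\theta\epsilon'-\eta)\leq2\nu+4n\theta\epsilon'+\eta .
\]
As $\eta$ is arbitrary, $\nu\leq22n\theta\epsilon'$. Now use the upper bound of \eqref{eq:comparison} with $\eta=\theta\epsilon'$, fix a general $q$ with $h(q)\leq\epsilon'$, and put $a=\pi g(q)$.
\end{proof}

\subsection{Curve case}
We prove Theorem \ref{bigthm:curves}. Let $(x_1,\dots,x_s)$ be a generic point of $V$. A circuit $I$ with at least three elements is a small $|I|$-gon. By Theorem \ref{thm:configuration} it comes from a one-dimensional group $G_I$, with points $g_{I,i}$ for $i\in I$.

\begin{lemme}\label{lemme:not-additive}
The group $G_I$ is $\Gm$ or an elliptic curve.
\end{lemme}
\begin{proof}
Suppose that $G_I=\Ga$ and use the notation of the previous subsection. Let $d$ be the degree of $g:\wt X\to\PP^1$ and let $l$ be the degree of $\wt X\to\loc(x)$. The slope of $g$ is at most $d/l$.
By \eqref{eq:progression} and Lemma \ref{lemme:additive}, a bound $d/l\leq\Delta$ will contradict our assumption on $\epsilon$.

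Put $F=\acl(b)$. The fields $F(\wt x)$ and $F(\tau\wt x)$ are extensions of degree $d$ of $F(g)=F(g+t)$. Over the affine line the first is ramified above a finite set $S\subset k$ and the second above $S-t$. These sets are disjoint because $t\notin k$.
The intersection of the two Galois closures is thus unramified over the affine line, hence trivial, and the two extensions are linearly disjoint. Therefore
\[
dl=[F(\wt x,\tau\wt x):F(x)]\leq l^2\,[F(x,\tau x):F(x)]\leq l^2\Delta,
\]
where the last inequality holds because $(b,x,\tau x)$ is small.
\end{proof}

Let $\omega_{I,i}\in\Omega_{\acl(x_i)/k}\subset\Omega_{\C/k}$ be the pull-back by $g_{I,i}$ of a fixed nonzero invariant form on $G_I$. Then
\begin{equation}\label{eq:forms}
\sum_{i\in I}\omega_{I,i}=0 .
\end{equation}

\begin{lemme}\label{lemme:compatible}
If $i$ lies in two circuits $I,J$ with at least three elements, then $\omega_{J,i}\in k^\times\omega_{I,i}$.
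\end{lemme}
\begin{proof}
Write $x=x_i$, $\omega=\omega_{I,i}$ and $\omega'=\omega_{J,i}=f\omega$, with $f\in\acl(x)^\times$. Let $(b,\tau,t)$ and $(b',\tau',t')$ be given by Lemma \ref{lemme:translation} for $I$ and $J$.
After conjugating the second triple over $\acl(x)$, we may assume that $b$ and $b'$ are independent over $x$. Then $x,b,b'$ are independent. Put $y=\tau x$ and $y'=\tau'x$. They are algebraic over $(b,x)$ and $(b',x)$ respectively, so $(b,b',y,y')$ is small.
The field $\acl(x,y,y')$ contains the coordinates of $t$ and $t'$, so $x,y,y'$ are independent.

Let $E=\acl(y,y')$ and $F=E\cap\acl(b,b')$. Since $((b,b'),(y,y'))$ is a web, the curve $\loc(y,y'/b,b')$ is defined over $F$. Hence $E$ has transcendence degree one over $F$, and the forms $\tau\omega,\tau'\omega'\in\Omega_{E/k}$ become linearly dependent over $E$ in
$\Omega_{E/F}$. By translation invariance, their images in $\Omega_{\C/\acl(b,b')}$ are those of $\omega$ and $\omega'=f\omega$, which are nonzero. It follows that $f\in E\cap\acl(x)=k$.
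\end{proof}

\begin{proof}[Proof of Theorem \ref{bigthm:curves}]
If $x_i$ is constant, let $g_i$ be the identity of $G_i=\Gm$. Divide the other coordinates into classes according to the field $\acl(x_i)$. We use a single pair $(G_i,g_i)$ for all indices in a class. If the class meets a circuit $I$ with at least three elements, say in $i$, take $(G_I,g_{I,i})$.
Note that $i$ can be exchanged in $I$ for any index of its class, keeping the same group and points. For any other class, take a point of $\Gm(\acl(x_i))$ which is not in $k$.

Let $\omega_i$ be the pull-back by $g_i$ of a nonzero invariant form, the same within each class. In characteristic zero a set of coordinates is algebraically dependent exactly when the corresponding $\omega_i$ are linearly dependent in $\Omega_{\C/k}$.
The space of linear relations between the $\omega_i$ is therefore spanned by one relation for each circuit. For circuits with one or two elements these relations are $\omega_i=0$ and $\omega_i=\omega_j$. For the others they have coefficients in $k$, by \eqref{eq:forms} and Lemma \ref{lemme:compatible}.

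Consequently the tangent space of $W=\loc(g_1,\dots,g_s)$ at a general point is the translate of a fixed subspace $\mathfrak h$ of the Lie algebra of $\prod_iG_i$. So $W(\C)$ is stable under $\exp(\mathfrak h_\C)$, its stabiliser has dimension $\dim W$, and $W$ is a coset.
Translating the $g_i$ by $k$-points makes it a subgroup. Together with Lemma \ref{lemme:not-additive} this proves (1).

For (2), apply Lemma \ref{lemme:canonical} with $n=1$, $g=g_i$ and $\pi$ the identity. The slope in that lemma equals $\theta=\deg g^*H/\deg L$, and we get the first inequality of \eqref{eq:comparable} with $\lambda=1/\theta$.
The height $\lambda\hat h(g(p)-a)$ comes from a nef $\ov M$ over $\wt X$ with $\deg M=\deg L$. The lower bound of Lemma \ref{lemme:comparison}, applied at a general point with $h(p)\leq\epsilon$, gives $\ov M\cdot\ov L/\deg L\leq\Delta\epsilon$.
The upper bound of the same lemma, with $\ov M$ as the reference bundle, gives $h\leq2h_{\ov M}+\Delta\epsilon$ outside a finite set.
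\end{proof}

\subsection{General case}
By Theorem \ref{thm:configuration}, an $s$-gon with $e(V)<1/\Delta$ comes from a connected commutative group. It remains to exclude additive subgroups.

\begin{proof}[Proof of Theorem \ref{bigthm:semiabelian}]
Suppose that the theorem fails for some $n,s,D$. There is then a sequence of $s$-gons $V_\beta$ of degree at most $D$, none of which comes from a semiabelian variety, with $e(V_\beta)<\epsilon_\beta\to0$. Each factor has degree at most $D$, so it spans a projective space of dimension less than $n+D$.
We may thus assume that all the $V_\beta$ lie in one product of projective spaces. After passing to a subsequence, their Chow points lie in a variety $S$ and eventually leave every proper closed subset of $S$.

The $V_\beta$ are abelian for large $\beta$, so the geometric generic member over $S$ is abelian. Apply Theorem \ref{thm:configuration} to it, and spread out over a finite cover of an open subset of $S$. For large $\beta$, the variety $V_\beta$ then comes from a group $G$ with Chevalley decomposition
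\[
0\longrightarrow\Gm^{l'}\times\Ga^l\longrightarrow G\overset{\pi}\longrightarrow A\longrightarrow0 ,
\]
and the following data vary in one family of finite type: this sequence, a symmetric very ample line bundle on $A$, the cover $\wt X$, an embedding of $\wt X$ by a fixed multiple of $L$, and the map $g$. We enlarge the family so that it contains all translates of $g$ by points of $G$.
We omit $\beta$ from the notation, and the constants in $O(\cdot)$ do not depend on it. By assumption $l\geq1$.

The slope in Lemma \ref{lemme:canonical} is bounded. After translating $g$, which does not affect \eqref{eq:progression}, we have $\hat h(\pi g(p))=O(h(p)+\epsilon)$ for general $p$. Give $A$ its N\'eron--Tate height and let $W\subset A^2\times\wt X^{12}$ be the graph of the dominant map
\[
P\dashrightarrow A^2,\qquad(p_0,\dots,p_{11})\longmapsto(\pi g(p_0),\pi g(p_1)).
\]
Then $\deg W=O(1)$ and $e(W)=O(\epsilon)$. By Lemma \ref{lemme:fibres}, over a general torsion point $(a_0,a_1)$ of $A^2$, any component $T\subset\wt X^{12}$ of the fibre satisfies $\deg T=O(1)$ and $e(T)=O(\epsilon)$.

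Let $U_j$ be the $j$-th projection of $T$. By \eqref{eq:progression}, $g$ maps $U_j$ generically finitely into the fibre of $\pi$ over $a_0+j(a_1-a_0)$, so $\dim U_j\leq l+l'$. At the generic point of $P$, for $i\neq j$, the pair $(p_i,p_j)$ has transcendence degree $2n$ over $k$, hence at least $2(l+l')$ over the function field of $A^2$.
As $(a_0,a_1)$ is general, it follows that $T$ dominates $U_i\times U_j$ and that $g(U_j)$ is dense in its fibre of $\pi$.

Choose lifts $\gamma_0,\gamma_1\in G(k)$ of $a_0,a_1$, put $\gamma_j=\gamma_0+j(\gamma_1-\gamma_0)$, and let $u:\ker\pi\to\Ga$ be the projection to one additive factor. The functions $u_j=u(g-\gamma_j)$ on $U_j$ are nonconstant and form an arithmetic progression on $T$.
They vary in a family of finite type, so their slopes are bounded. By Lemma \ref{lemme:additive}, $e(T)$ is bounded away from zero. This contradicts $e(T)=O(\epsilon)$.
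\end{proof}

We finish with the applications.

\begin{proof}[Proof of Corollary \ref{bigcor:applications}]
Canonical heights are nef, so (1) is a case of Theorem \ref{bigthm:curves}. For (2), the capacity of a closed neighbourhood of $E_i$ of radius $\eta$ tends to $\capa(E_i)$ as $\eta\to0$. We may therefore assume that the Green function $g_{E_i}$ with pole at infinity exists and is continuous.
Consider the semipositive metric on $\OO(1)$ with potential $g_{E_i}+\log^+\capa(E_i)$ at the archimedean place and $\log^+|z|_p$ at each prime $p$. Its height is nonnegative on $k$, and at infinity it equals $\log^+\capa(E_i)-\log\capa(E_i)\geq0$. So it is a nef height.
It takes the value $\log^+\capa(E_i)$ at every algebraic integer with all its conjugates in $E_i$. Hence $1/\Delta\leq e(V)\leq\sum_i\log^+\capa(E_i)$.
\end{proof}

\end{document}
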